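\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
\def\ZZ{\mathbb{Z}}
\def\calG{\mathcal{G}}
\def\calH{\mathcal{H}}
\def\calM{\mathcal{M}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calV{\mathcal{V}}
\def\gp{\mathfrak{p}}
\def\Kbar{\overline{K}}
\def\Lbar{\overline{L}}
\def\wh{\widehat}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\geo}{geo}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
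\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Anderson motives and the parabolicity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $M$ be an Anderson motive over a finitely generated field. We prove that at
every place of the coefficient field, the monodromy group of the isocrystal of
$M$ is the stabilizer of the slope filtration in the motivic Galois group. This
is the function field form of Crew's parabolicity conjecture. We deduce the Tate
conjecture at the characteristic place for semisimple motives, and show that it
fails for pure motives in general. For Drinfeld modules of special characteristic
without extra endomorphisms, we also prove that the Galois image is open in the
adjoint group at the two places omitted from the theorem of Devic and Pink.
\end{abstract}

\section{Introduction: the parabolicity conjecture}

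An overconvergent $F$-isocrystal has two monodromy groups, according to whether
or not one remembers that it is overconvergent. Crew \cite{crew} asked whether
the smaller one is parabolic in the larger, and D'Addezio \cite{daddezio} settled
the question, building on work of de~Jong \cite{dejong} and Tsuzuki
\cite{tsuzuki}. An Anderson $A$-motive \cite{anderson1} gives rise to a similar
pair of groups at each place of the fraction field of $A$: its motivic Galois
group, and the monodromy group of its isocrystal. In this paper we determine the
second group in terms of the first (Theorem~\ref{thm:parabolic}), and apply this
to the Tate conjecture (Theorem~\ref{thm:tate}) and to the Galois representations
of Drinfeld modules (Theorem~\ref{thm:open}).

Away from the characteristic place and from $\infty$, the isocrystal is just a
Galois representation, and the situation is well understood. There the Tate
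conjecture is due to Taguchi \cite{taguchi} and Tamagawa \cite{tamagawa}, and
Stalder \cite{stalder} proved semisimplicity and identified the two groups. At
the remaining places the isocrystal can have several slopes, and less is known.
The Tate conjecture holds there over finite base fields \cite{ah, bh}. Zywina
\cite{zywina} proved it at $\infty$ for Drinfeld modules, and Mornev notes in
\cite{mornev} that the full faithfulness extends to pure motives; in these cases
only one slope occurs. For local full faithfulness theorems in the style of
de~Jong, due to Watson and to Mornev, see \cite{mornev}. We know of no earlier
determination of the monodromy group of a general motive at a place with several
slopes.

We first recall the $p$-adic statement, which serves only as a model.
\begin{theorem}[D'Addezio]
Let $\mathcal{E}^\dagger$ be an overconvergent $F$-isocrystal with constant
Newton polygon on a smooth geometrically connected variety over a perfect field.
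Then the monodromy group of the underlying convergent isocrystal is the
stabilizer of the slope filtration in the monodromy group of
$\mathcal{E}^\dagger$.
\end{theorem}

Now let $k = \FF_q$, let $K$ be a finitely generated field over $k$, and put
$\Gal_K = \Gal(K^{\sep}/K)$. Let $F$ be a global function field containing $k$.
For a field $C \supseteq k$, let $C_K$ be the total ring of fractions of
$K \otimes_k C$. For a local field $L = k_L((t))$ containing $k$, put
$\wh{L}_K = (K \otimes_k k_L)((t))$. These rings carry the endomorphism $\sigma$
which is the $q$-th power map on $K$ and the identity on $C$ or $L$. A
\emph{$\tau$-module} over such a ring is a finite free module $M$ with a
$\sigma$-linear map $\tau: M \to M$ whose image generates $M$. An
\emph{isocrystal} is a $\tau$-module over $\wh{L}_K$.

The $A$-motives over $K$ up to isogeny, with $\Frac A = F$, form a full
subcategory of the $\tau$-modules over $F_K$ which is closed under subobjects
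\cite{stalder}. We will therefore work with an arbitrary $\tau$-module $M$ over
$F_K$; this also covers shtukas with any number of legs. For each place $v$ of
$F$, base extension gives an isocrystal $M_v$ with coefficients in $F_v$. It has
an increasing slope filtration $\Fil_\lambda M_v$.

Choose a finite separable extension $L$ of $F_v$ over which the slopes become
integers, and put $\wh{M} = M \otimes \wh{L}_K$. On isocrystals with integer
slopes we have the $L$-valued fibre functor
\[
\omega(N) = \bigoplus_{\lambda \in \ZZ} \omega_\lambda(N), \qquad
\omega_\lambda(N) = \{x \in N \otimes \wh{L}_{\Kbar} : \tau x = t^\lambda x\}.
\]
Let $G$ and $H$ be the automorphism groups of $\omega$ on the Tannakian
categories generated by $M$ and by $\wh{M}$, respectively. Thus $G$ is the
motivic Galois group of $M$, and $H \subseteq G \subseteq \GL(\omega(\wh{M}))$
are group schemes over $L$. The grading defines the \emph{Newton cocharacter}
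$\nu: \GG_m \to H$, and the action on $\Kbar$ defines a representation
$\rho: \Gal_K \to H(L)$ commuting with $\nu$. Our main result is the following.

\begin{theorem} \label{thm:parabolic}
Let $M$ be a $\tau$-module over $F_K$, and let $v$ be any place of $F$.
\begin{enumerate}
\item[(a)] The group $H$ is the stabilizer in $G$ of the slope filtration of
$\omega(\wh{M})$.
\item[(b)] The Zariski closure of $\rho(\Gal_K)\,\nu(L^\times)$ is the
centralizer of $\nu$ in $G$.
\end{enumerate}
\end{theorem}

When $G^\circ$ is reductive, $H^\circ$ is thus a parabolic subgroup, and (b)
describes a Levi factor. From this we obtain analogues of de~Jong's theorem on
homomorphisms of abelian varieties and their $p$-divisible groups
\cite{dejong}, and of the minimal slope theorem of \cite{tsuzuki, daddezio}.

\begin{theorem} \label{thm:tate}
Let $M_1, M_2$ be semisimple $\tau$-modules over $F_K$, and let $v$ be any place
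of $F$.
\begin{enumerate}
\item[(a)] The map $\Hom(M_1,M_2) \otimes_F F_v \to \Hom(M_{1,v}, M_{2,v})$ is
bijective.
\item[(b)] Suppose that all slopes of $M_{1,v}$ and $M_{2,v}$ are at least
$\lambda$. Then the $\Fil_\lambda M_{i,v}$ are semisimple, and every morphism
$\Fil_\lambda M_{1,v} \to \Fil_\lambda M_{2,v}$ is induced by an element of
$\Hom(M_1,M_2) \otimes_F F_v$.
\end{enumerate}
\end{theorem}

For instance, let $\phi$ be a Drinfeld $A$-module over $K$ of rank $r$,
characteristic $\gp_0 \neq 0$ and height $h$. Its motive $M$ is simple, and the
rational Tate module $V_{\gp_0}(\phi)$, of dimension $r-h$, is dual to the Galois
representation attached to $\Fil_0 M_{\gp_0}$. So $V_{\gp_0}(\phi)$ is
semisimple, and $\phi$ is isogenous to every Drinfeld module $\phi'$ over $K$ for
which $V_{\gp_0}(\phi')$ shares a constituent with it.

One can say more about the Galois image. Over $\Kbar$, the isocrystal $M_v$ has
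automorphism group
\[
J_{\gp_0} = \GL_{r-h}(F_{\gp_0}) \times D_h^\times, \qquad J_\infty = D_r^\times
\]
for $v = \gp_0$ and $v = \infty$ respectively, where $D_n$ is a central division
algebra of degree $n$ over $F_v$. The group
$\Gal_K^{\geo} = \Gal(K^{\sep}/K\overline{k})$ acts through a representation
$\rho_v$ with values in $J_v$, recalled in Section~\ref{sec:drinfeld}. The first
component of $\rho_{\gp_0}$ is dual to $V_{\gp_0}(\phi)$, and $\rho_\infty$ is
the representation with which Yu \cite{yu} formulated the Sato--Tate law. Pink
\cite{pink2} and Devic and Pink \cite{dp} found the Galois image at all places
other than these two. Zywina \cite{zywina} found the image at $\infty$ in generic
characteristic.

\begin{theorem} \label{thm:open}
Suppose that $\End_{K^{\sep}}(\phi|B) = A$ for every integrally closed infinite
subring $B$ of $A$. Then $\rho_{\gp_0}(\Gal_K^{\geo})$ contains an open subgroup
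of $\SL_{r-h}(F_{\gp_0}) \times \SL_1(D_h)$, and $\rho_\infty(\Gal_K^{\geo})$
contains an open subgroup of $\SL_1(D_r)$.
\end{theorem}

The hypothesis is that of \cite[Theorem~1.1]{dp}. At $\infty$ the theorem
determines the image up to commensurability. At $\gp_0$ it leaves open the image
of the determinant (Remark~\ref{rem:det}).

All three theorems rest on a criterion for a subobject of $\wh{M}$ to contain an
algebraic vector (Theorem~\ref{thm:descent}). Its proof uses only the Frobenius
structure, and works directly in any transcendence degree.

We end with a negative result. For overconvergent $F$-isocrystals, full
faithfulness requires no semisimplicity hypothesis \cite{kedlaya}. In
Theorem~\ref{thm:tate}(a) the hypothesis cannot be dropped, or even replaced by
purity; we give a counterexample in Proposition~\ref{prop:counter}.

\section{Preliminary remarks} \label{sec:prelim}

In this section we collect what we need about slopes, Tannakian groups and change
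of coefficients. None of it is new. Throughout, $L = k_L((t))$ is a local field
containing $k$.

The ring $K \otimes_k k_L$ is a finite product of fields. They are permuted
transitively by $\sigma$, because the invariants of $\sigma$ form the field
$k_L$. The same description then applies to $\wh{L}_K$, and to $C_K$ for any
subfield $C$ of $L$ containing $k$. It follows by counting dimensions that every
$\tau$-stable submodule of a $\tau$-module over one of these rings is again a
$\tau$-module. The invariants of $\sigma$ in $\wh{L}_K$ are $L$, and those in
$C_K$ are $C_K \cap L = C$. So the $\tau$-modules form Tannakian categories over
$L$ and $C$, respectively. For $\calM$ a $\tau$-module over $L_K$, we write
$\wh{\calM} = \calM \otimes \wh{L}_K$.

We define the slopes of an isocrystal $N$ by regarding it as a $\tau$-module over
$K((t))$. By the Dieudonn\'e--Manin classification \cite[Theorem~2.4.5]{laumon},
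$N \otimes \Kbar((t))$ is functorially a direct sum of subspaces $N_\lambda$,
where $N_\lambda$ has a basis on which some power $\tau^m$ acts by
$t^{m\lambda}$. Hence if $|\cdot|$ is the $t$-adic supremum norm for some basis
of $N$, there is a constant $c \geq 1$ with
\begin{equation} \label{eq:growth}
c^{-1} |t|^{m\lambda} |x| \leq |\tau^m x| \leq c\,|t|^{m\lambda} |x|
\qquad (x \in N_\lambda,\ m \in \ZZ).
\end{equation}
The \emph{slopes} are the $\lambda$ with $N_\lambda \neq 0$, and $N$ is
\emph{isoclinic} if there is at most one. Extending $L$ multiplies the slopes by
the ramification index.

\begin{lemma}
The subspace $\bigoplus_{\mu \leq \lambda} N_\mu$ is the base extension of a
subobject $\Fil_\lambda N$ of $N$.
\end{lemma}
\begin{proof}
Choose a $K((t))$-subspace $W$ of $N$ whose base extension is complementary to
$\bigoplus_{\mu > \lambda} N_\mu$. That base extension is the graph of a linear
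map $f: \bigoplus_{\mu \leq \lambda} N_\mu \to \bigoplus_{\mu > \lambda} N_\mu$.
The span of $\tau^m W$ is the graph of $\tau^m f \tau^{-m}$, which tends to $0$
by \eqref{eq:growth}. These spans are defined over $K((t))$, and $K((t))$ is
closed in $\Kbar((t))$, so their limit is defined over $K((t))$ too. It is stable
under $\tau$ and $L$.
\end{proof}

If $N$ is isoclinic of slope $0$, then by \eqref{eq:growth} the $K[[t]]$-span of
the $\tau$-orbit of a basis is a lattice. It is generated by its image under
$\tau$, since the determinant has slope $0$. Applying
\cite[Proposition~4.1.1]{katz} modulo powers of $t$ and then twisting, we see
that for $\lambda \in \ZZ$, the functor $\omega_\lambda$ is an equivalence from
isoclinic isocrystals of slope $\lambda$ to continuous representations of
$\Gal_K$ over $L$. Moreover, for any $N$ with integer slopes we have a natural
isomorphism
\begin{equation} \label{eq:compare}
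\omega(N) \otimes_L \wh{L}_{\Kbar} \cong N \otimes \wh{L}_{\Kbar}.
\end{equation}

We next compare coefficients in $F$ and in $L$. The following facts are
essentially contained in \cite{stalder}. For $F \subset L$ and $M$ over $F_K$,
write $M_L = M \otimes L_K$.

\begin{lemma} \label{lem:coeff}
Let $M$ and $M'$ be $\tau$-modules over $F_K$.
\begin{enumerate}
\item[(a)] Every subobject of $M_L$ is a sum of subobjects $f(Q_L)$, where $Q$ is
a subobject of some $M^{\oplus m}$ and $f: M_L^{\oplus m} \to M_L$ is given by
$m$ elements of $L$.
\item[(b)] We have $\Hom(M,M') \otimes_F L = \Hom(M_L, M'_L)$.
\item[(c)] If $M$ is semisimple and $L/F$ is separable, then $M_L$ is semisimple.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $L_K$ is a localization of its subring $F_K \otimes_F L$. So a subobject
of $M_L$ is generated by its intersections with the modules $M \otimes_F W$, for
$W$ a finite-dimensional $F$-subspace of $L$. This gives (a).

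For (b), it suffices to show that each $\tau$-invariant $x \in M_L$ lies in
$M \otimes_F L$. The elements $b \in F_K \otimes_F L$ with
$bx \in M \otimes_F L$ form a nonzero $\sigma$-stable ideal. For some $W$, this
ideal meets the trivial $\tau$-module $F_K \otimes_F W$ in a nonzero subobject.
That subobject is again trivial, so it contains a nonzero element of $W$, which
is a unit.

In (c), each $Q$ in (a) is a direct summand. Hence every subobject of $M_L$ has
the form $\mathfrak{a} M_L$ for a right ideal $\mathfrak{a}$ of
$\End(M) \otimes_F L$. This algebra is semisimple, so $\mathfrak{a}$ is generated
by an idempotent.
\end{proof}

By a \emph{tensor construction} on an object, we mean anything obtained from it
by direct sums, tensor products, duals and exterior powers. We will repeatedly
use Chevalley's theorem: every closed subgroup scheme of $\GL(W)$ is the
stabilizer of a line in some tensor construction on $W$.

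For a $\tau$-module $\calM$ over $L_K$ such that $\wh{\calM}$ has integer slopes,
let $G(\calM)$ and $H(\calM)$ be the Tannakian groups of $\calM$ and
$\wh{\calM}$ with respect to $\omega$. Their categories of representations are
the categories generated by $\calM$ and $\wh{\calM}$ \cite{deligne}.

\begin{lemma} \label{lem:samegroup}
In the notation of the introduction, $G = G(M_L)$ and $H = H(M_L)$.
\end{lemma}
\begin{proof}
Only the inclusion $G \subseteq G(M_L)$ needs proof. By Chevalley's theorem,
$G(M_L)$ is the stabilizer of $\omega(\wh{\calN})$ for a subobject $\calN$ of a
tensor construction on $M_L$. By Lemma~\ref{lem:coeff}(a), this subspace is
stable under $G$.
\end{proof}

\section{Reduction to a descent theorem}

In this section we deduce Theorems~\ref{thm:parabolic} and~\ref{thm:tate} from
the following statement, whose proof is postponed to Section~\ref{sec:cartier}.

\begin{theorem} \label{thm:descent}
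Let $\calM$ be a nonzero $\tau$-module over $L_K$, and let $N$ be a subobject of
$\wh{\calM}$. If the largest slope of $\wh{\calM}$ is a slope of $N$, then
$N \cap \calM \neq 0$.
\end{theorem}

\begin{remark}
The hypothesis on slopes is needed. Take $K = k(y)$ and $L = k((t))$, and define
$\calM$ by $\tau e_0 = t e_0$ and $\tau e_1 = e_1 + y e_0$. For
$z = \sum_{i \geq 0} y^{q^i} t^i$, the vector $e_1 + z e_0$ spans a subobject of
slope $0$. It meets $\calM$ trivially, because the coefficients of an element of
$L_K$ have degrees in $y$ bounded by a linear function of $i$.
\end{remark}

We will mostly use the dual form. It corresponds to the minimal slope property of
$\dagger$-hulls in \cite{daddezio}.

\begin{prop} \label{prop:hull}
Let $\calM$ be a $\tau$-module over $L_K$, and let $N$ be an isoclinic subobject
of $\wh{\calM}$ of slope $\lambda$. Then $N = \Fil_\lambda \wh{\calM'}$ for some
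subobject $\calM'$ of $\calM$.
\end{prop}
\begin{proof}
We may assume $N \neq 0$. Let $\calM'$ be the annihilator of the subobject
$N^\perp \cap \calM^\vee$ of $\calM^\vee$. Then $N \subseteq \wh{\calM'}$, and
after replacing $\calM$ by $\calM'$ we have $N^\perp \cap \calM^\vee = 0$. By
Theorem~\ref{thm:descent}, the largest slope of $\wh{\calM}^\vee$ is not a slope
of $N^\perp = (\wh{\calM}/N)^\vee$. Thus the smallest slope of $\wh{\calM}$ does
not occur in $\wh{\calM}/N$. It must then be $\lambda$, and
$N = \Fil_\lambda \wh{\calM}$.
\end{proof}

By Lemma~\ref{lem:samegroup}, the next result contains
Theorem~\ref{thm:parabolic}. The passage from Proposition~\ref{prop:hull} to the
first assertion follows \cite{daddezio}.

\begin{prop} \label{prop:parabolic}
Let $\calM$ be a $\tau$-module over $L_K$ such that $\wh{\calM}$ has integer
slopes. Let $P$ and $Z$ be the stabilizer of the slope filtration and the
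centralizer of $\nu$ in $G(\calM)$. Then $H(\calM) = P$, and $Z$ is the Zariski
closure of $\rho(\Gal_K)\,\nu(L^\times)$.
\end{prop}
\begin{proof}
Since the slope filtration consists of subobjects, $H(\calM) \subseteq P$. By
Chevalley's theorem, $H(\calM)$ is the stabilizer of $\omega(N)$ for a rank one
subobject $N$ of $\wh{\calV}$, where $\calV$ is a tensor construction on $\calM$.
Having rank one, $N$ is isoclinic, say of slope $\lambda$.
Proposition~\ref{prop:hull} gives a subobject $\calV'$ of $\calV$ with
\[
\omega(N) = \omega(\wh{\calV'}) \cap \omega(\Fil_\lambda \wh{\calV}).
\]
The first space on the right is stable under $G(\calM)$, and the second is stable
under $P$. Hence $P \subseteq H(\calM)$.

Let $Z'$ be the Zariski closure in the statement; clearly $Z' \subseteq Z$. Write
$Z'$ as the stabilizer of a line $\ell \subseteq \omega(\wh{\calV})$, for another
tensor construction $\calV$. Then $\ell$ is a Galois stable line in some
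$\omega_\lambda(\wh{\calV})$, so it comes from a subobject of
$\Fil_\lambda \wh{\calV}/\Fil_{\lambda-1} \wh{\calV}$. Taking the preimage in
$\Fil_\lambda \wh{\calV}$, we see that
$\ell \oplus \omega(\Fil_{\lambda-1} \wh{\calV})$ is stable under
$H(\calM) = P$. The group $Z \subseteq P$ also preserves the grading, so it
preserves $\ell$. Hence $Z \subseteq Z'$.
\end{proof}

A representation which is semisimple over the imperfect field $L$ need not remain
so over $\Lbar$, so we cannot assume that $G^\circ$ is reductive in
Theorem~\ref{thm:tate}. The following substitute will suffice.

\begin{lemma} \label{lem:central}
The group $G$ of a $\tau$-module $M$ over $F_K$ is smooth. If $M$ is semisimple
and $S$ is the maximal central torus of $G^\circ_{\Lbar}$, then every character
of $G^\circ_{\Lbar}$ which is trivial on $S$ is trivial.
\end{lemma}
\begin{proof}
At almost every place of $F$, the matrix of $\tau$ and its inverse are integral,
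so the isocrystal is isoclinic of slope $0$. By Theorem~\ref{thm:parabolic}(b),
the motivic Galois group formed at such a place is the Zariski closure of a group
of rational points, and so is smooth. Any two fibre functors become isomorphic
over a common extension field \cite{deligne}, so $G$ is smooth.

Now let $M$ be semisimple. Since $L/F$ is separable, $W = \omega(\wh{M})$ is a
semisimple representation of $G$, by Lemmas~\ref{lem:coeff}(c)
and~\ref{lem:samegroup}. It remains semisimple over $L^{\sep}$. By smoothness and
Clifford's theorem, $W \otimes L^{\sep}$ is a direct sum of simple
$G^\circ(L^{\sep})$-modules $W_i$. The group algebra acts on $W_i$ through a
simple algebra whose centre is purely inseparable over $L^{\sep}$. Hence the
composition factors of $W_i \otimes \Lbar$ are all isomorphic.

Let $S'$ be a maximal torus in the radical of $G^\circ_{\Lbar}$. The radical acts
by scalars on any irreducible representation, so $S'$ has only one weight on each
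$W_i \otimes \Lbar$. As $W$ is faithful, $S'$ is central, and so $S' = S$. A
character trivial on $S$ is therefore trivial on the radical. It factors through
a semisimple group, and so is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
Put $M = M_1 \oplus M_2$. For (a), it is enough to prove that
$\End(M) \otimes_F L = \End(\wh{M})$. By Lemmas~\ref{lem:coeff}(b)
and~\ref{lem:samegroup}, this means that every nonzero
$x \in \End(\omega(\wh{M}))$ fixed by $H$ is fixed by $G$.

Let $Y$ be the $G$-module generated by $x$. The line $Lx$ corresponds to a
trivial isocrystal of rank one. By Proposition~\ref{prop:hull}, it lies in a
$G$-module whose quotient by $Lx$ has only positive $\nu$-weights. Hence all
weights of $\nu$ on $Y/Lx$ are positive.

The torus $S$ of Lemma~\ref{lem:central} commutes with $\nu$. So it lies in
$H_{\Lbar}$ by Theorem~\ref{thm:parabolic}(a), and fixes $x$. Being normal in
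$G_{\Lbar}$, it acts trivially on $Y \otimes \Lbar$. By Lemma~\ref{lem:central},
the character $\det Y$ is trivial on $G^\circ$, so the weights of $\nu$ on $Y$
have sum zero. This forces $Y = Lx$. Thus $Y$ comes from a rank one $\tau$-module
$\calV$ over $L_K$ with $\wh{\calV}$ trivial. Proposition~\ref{prop:parabolic}
gives $G(\calV) = H(\calV) = 1$, so $G$ fixes $x$.

For (b), we take $L = F_v$, as Proposition~\ref{prop:hull} allows arbitrary
slopes. Every subobject of $\Fil_\lambda \wh{M}$ is $\Fil_\lambda \wh{\calM'}$
for some $\calM' \subseteq M_L$. By Lemma~\ref{lem:coeff}(c), $\calM'$ is a
direct summand, so $\Fil_\lambda \wh{M}$ is semisimple. Given a morphism $f$ as
in (b), choose $\calM'$ so that $\Fil_\lambda \wh{\calM'}$ is the graph of $f$,
and let $p_i: \calM' \to M_{i,L}$ be the projections. By semisimplicity there is
a morphism $s: M_{1,L} \to \calM'$ with $p_1 s p_1 = p_1$. Since $p_1$ induces an
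isomorphism on $\Fil_\lambda$, the morphism $s$ induces its inverse. So $p_2 s$
induces $f$, and we conclude by Lemma~\ref{lem:coeff}(b).
\end{proof}

\section{Cartier operators: proof of the descent theorem} \label{sec:cartier}

We now prove Theorem~\ref{thm:descent}. The idea is to apply the inverse of
Frobenius many times. This contracts degrees in $K$, while the hypothesis on
slopes prevents it from magnifying $t$-adic errors. Since $K$ is not perfect, the
inverse must be replaced by a finite family of Cartier operators. Their
contracting property goes back to Dwork, and is used in a similar form by
Christol \cite{christol} and Anderson \cite{anderson2}. When $\wh{\calM}$ is
isoclinic of slope $0$, the theorem is a form of Tamagawa's \cite{tamagawa}.

By restriction of scalars, we may assume $L = k((t))$. Choose a basis of $\calM$,
so that $\wh{\calM} = K((t))^n$ with the supremum norm, and
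$\tau(x) = \Psi^{-1} \sigma(x)$ for some $\Psi \in \GL_n(L_K)$. Multiplying
$\tau$ by an element of $L_K^\times$ shifts all slopes by the same amount and
does not change the subobjects. We may thus assume that $\Psi$ has entries in
$K \otimes_k L$.

Choose a basis $b_1, \dots, b_s$ of $K$ over its subfield of $q$-th powers.
Define $k$-linear maps $\psi_j: K \to K$ by $x = \sum_j b_j \psi_j(x)^q$, and
extend them coefficientwise to $K((t))$ and $K((t))^n$. They are $L$-linear, and
for $x, y \in K((t))$,
\begin{equation} \label{eq:psi}
\psi_j(\sigma(y) x) = y\, \psi_j(x), \qquad \max_j |\psi_j(x)| = |x|.
\end{equation}
Put $U_j(x) = \psi_j(\Psi x)$. For a word $w = (j_1, \dots, j_m)$ of length
$|w| = m$, put $U_w = U_{j_m} \circ \cdots \circ U_{j_1}$.

\begin{lemma} \label{lem:norms}
The operators $U_w$ preserve every subobject of $\wh{\calM}$. For
$x \in \wh{\calM}$ and $m \geq 1$,
\[
\max_{|w| = m} |U_w x| = |\tau^{-m} x|,
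\]
where the right side is computed in $\Kbar((t))^n$.
\end{lemma}
\begin{proof}
If $x$ lies in a subobject $N$, then $x = \sum_i a_i \tau(x_i)$ with
$a_i \in K((t))$ and $x_i \in N$. So $\Psi x = \sum_i a_i \sigma(x_i)$, and
$U_j x = \sum_i \psi_j(a_i) x_i \in N$ by \eqref{eq:psi}. For the second
assertion, put $\Psi_m = \sigma^{m-1}(\Psi) \cdots \sigma(\Psi) \Psi$. By
\eqref{eq:psi} and induction,
$U_w x = \psi_{j_m} \cdots \psi_{j_1}(\Psi_m x)$, so the maximum is
$|\Psi_m x|$. Finally, $\Psi_m x = \sigma^m(\tau^{-m} x)$, and $\sigma$ is an
isometry.
\end{proof}

\begin{lemma} \label{lem:contract}
There exist a $k$-algebra $B$ with fraction field $K$, and a finite-dimensional
$k$-subspace $B' \subseteq B$, with the following property: for each
$x \in (B \otimes_k L)^n$, we have $U_w x \in (B' \otimes_k L)^n$ for all
sufficiently long words $w$.
\end{lemma}
\begin{proof}
Choose a finitely generated $k$-algebra $B_0$ with fraction field $K$ such that
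$\Psi$ has entries in $B_0 \otimes L$. Since $B_0$ is finite over its subring of
$q$-th powers, there is a nonzero $g \in B_0$ with
$\psi_j(B_0) \subseteq g^{-1} B_0$ for all $j$. Then $B = B_0[1/g]$ is stable
under the $\psi_j$, because $\psi_j(x/g^{qi}) = \psi_j(x)/g^i$.

Fix generators $y_1, \dots, y_a$ of $B$, and let $B_{\leq d}$ be the span of the
monomials of degree at most $d$ in them. Such a monomial has the form
$(y^\alpha)^q y^\beta$, where $y^\alpha$ has degree at most $d/q$ and all
$\beta_i < q$. Its image under $\psi_j$ is $y^\alpha \psi_j(y^\beta)$. There are
finitely many $\beta$, and the entries of $\Psi$ have bounded degree. So there is
a constant $e$ such that for all $d$ and $j$,
\[
U_j (B_{\leq d} \otimes L)^n \subseteq (B_{\leq d/q + e} \otimes L)^n.
\]
The iterates of $d \mapsto d/q + e$ converge to $d_0 = qe/(q-1)$, so we may take
$B' = B_{\leq d_0 + 1}$.
\end{proof}

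\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Let $\mu$ be the largest slope of $\wh{\calM}$, and put $\theta = |t|^{-\mu}$.
Since $\mu$ is a slope of $N$, some $x_0 \in N$ has a nonzero component in the
slope $\mu$ part of $\Kbar((t))^n$. By \eqref{eq:growth}, there is a constant
$c \geq 1$ such that for all $m \geq 1$ and all $x \in \wh{\calM}$,
\begin{equation} \label{eq:bounds}
|\tau^{-m} x| \leq c\,\theta^m |x|, \qquad |\tau^{-m} x_0| \geq c^{-1} \theta^m.
\end{equation}

Let $B, B'$ be as in Lemma~\ref{lem:contract}, and put
$X = (B' \otimes L)^n$. This is a finite-dimensional $L$-subspace of $\calM$.
Fix a positive integer $i$. Only finitely many coefficients of $x_0$ precede that
of $t^i$. Clearing their denominators, we find a nonzero $g \in B$ with
\[
g x_0 = x' + x'', \qquad x' \in (B \otimes L)^n, \quad |x''| \leq |t|^i.
\]
Choose $m$ so large that $U_w x' \in X$ whenever $|w| = m$. The norm is trivial
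on $\Kbar$, so $|\tau^{-m}(g x_0)| = |\tau^{-m} x_0|$. By Lemma~\ref{lem:norms}
and \eqref{eq:bounds}, there is a word $w$ of length $m$ with
\[
|U_w(g x_0)| \geq c^{-1} \theta^m, \qquad |U_w x''| \leq c\,\theta^m |t|^i.
\]
The vector $U_w(g x_0)$ lies in $N$. Multiplying it by a power of $t$, we obtain
$u_i \in N$ of norm $1$ whose distance from $X$ is at most $c^2 |t|^i$.

Since $L$ is locally compact, the unit sphere of $X$ is compact. So a subsequence
of the $u_i$ converges to a vector $u \in X$ of norm $1$. As $N$ is closed in
$\wh{\calM}$, we have $u \in N \cap \calM$.
\end{proof}

\section{More monodromy: Drinfeld modules} \label{sec:drinfeld}

In this section we prove Theorem~\ref{thm:open}. Zariski density does not imply
openness in characteristic $p$, because a compact group may be defined over a
proper closed subfield of $F_v$. We exclude this by applying
Proposition~\ref{prop:parabolic} with coefficients in such a subfield.

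We take $k = \FF_p$, so that the motive of $\phi$ is the ring $K\{\tau\}$ of all
additive polynomials, with $A$ acting by right multiplication. Let $M$ be the
resulting $\tau$-module of rank $r$ over $F_K$, and let $v$ be $\gp_0$ or
$\infty$. Over $\Kbar$, the isocrystal $M_\infty$ is simple, while $M_{\gp_0}$ is
the sum of a trivial isocrystal of rank $r-h$ and a simple one of rank $h$ and
positive slope (see \cite[Chapter~2]{laumon} and \cite{mornev}). Identify $M_v$
over $\Kbar$ with the base extension of an isocrystal over $\overline{k}$. The
two resulting actions of $\Gal_K^{\geo}$ differ by a continuous homomorphism to
$J_v$, and this is $\rho_v$. We regard $J_v$ as an algebraic group over $F_v$,
write $J_v^1$ for its derived group, and put $\Gamma = \rho_v(\Gal_K^{\geo})$.

We will quote two results. The first is \cite[Theorem~1.1(a)]{dp}.

\begin{theorem}[Devic, Pink] \label{thm:dp}
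Under the hypothesis of Theorem~\ref{thm:open}, the image of $\Gal_K^{\geo}$ on
$\prod_{\gp \neq \gp_0} T_\gp(\phi)$ is commensurable with
$\prod_{\gp \neq \gp_0} \SL_r(A_\gp)$.
\end{theorem}

The second is \cite[Theorem~0.2]{pink1}. A tilde denotes the simply connected
cover, to which commutators lift canonically.

\begin{theorem}[Pink] \label{thm:pink}
Let $R$ be a finite product of local fields, and let $\calG$ be a group over $R$
with absolutely simple adjoint fibres. Let $\Delta \subseteq \calG(R)$ be a
compact subgroup which is Zariski dense in each fibre. Then there exist a closed
semisimple subring $E$ over which $R$ is finite, a group $\calH$ over $E$ with
absolutely simple adjoint fibres, and an isogeny $\calH_R \to \calG$ with nowhere
vanishing derivative, with the following properties. The group $\Delta$ lies in
the image of $\calH(E)$, and the closed subgroup of $\widetilde{\calG}(R)$
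generated by the commutators of $\Delta$ is the image of an open subgroup of
$\widetilde{\calH}(E)$.
\end{theorem}

For groups of type $A$, such an isogeny is an isomorphism
\cite[Section~1]{pink1}.

Let $L_0$ be a closed subfield of $F_v$ with $[F_v : L_0] < \infty$. Regard
$M_{F_v}$ as a $\tau$-module over $(L_0)_K$, and extend coefficients to a finite
extension $L$ of $L_0$ over which the slopes are integers. With
$\Lambda = F_v \otimes_{L_0} L$, the result is
\[
\calM = M \otimes_{F_K} (\Lambda \otimes_L L_K),
\]
viewed as a $\tau$-module over $L_K$. By \eqref{eq:compare},
$W = \omega(\wh{\calM})$ is a free $\Lambda$-module of rank $r$, and its graded
pieces $W_\lambda$ are also free.

\begin{lemma} \label{lem:big}
The group $G(\calM)$ contains $\Res_{\Lambda/L} \SL_\Lambda(W)$.
\end{lemma}
\begin{proof}
Let $\mathbf{S}(\calM)$ be the group scheme over $L_K$ of $\Lambda$-linear
automorphisms of the module $\calM$ with $\Lambda$-determinant $1$. By
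Chevalley's theorem and \eqref{eq:compare}, it suffices to show that every
subobject $\calN$ of a tensor construction on $\calM$ is stable under
$\mathbf{S}(\calM)$. We will move this question to another local field, over
which Theorem~\ref{thm:dp} applies.

By Theorem~\ref{thm:dp}, there is a nonzero $a \in \gp_0$ such that the Galois
image on $T = \prod_{\gp \nmid a} T_\gp(\phi)$ contains
$\prod_{\gp \nmid a} \SL_r(A_\gp)$. Put $A' = A[1/a]$. By strong approximation,
$A'$ is dense in $F_v$. Hence it is Zariski dense in $\Lambda$, viewed as an
affine space over $L$.

Choose an $L$-basis of $\Lambda$ containing $1$. Let $C_0 \subset L$ be a
finitely generated $k$-algebra, large enough that the $C_0$-span $\Lambda_0$ of
this basis is a ring containing $A'$. Put $C = \Frac C_0$. The Artinian ring
$\Lambda_0 \otimes_{C_0} C$ contains $F$, so $\calM$ has the model
$M \otimes_{F_K} (\Lambda_0 \otimes_{C_0} C_K)$ over $C_K$. After enlarging
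$C_0$, we may assume that $\calN$ is also defined over $C_K$.

By Noether normalization, $C_0$ is finite over a polynomial ring. That ring
embeds in $k[[z]]$, which has infinite transcendence degree over $k$. Hence $C_0$
embeds in the ring of integers $\calO_{L'}$ of a local field $L'$. Let
$\Lambda'$, $\calM'$, $\calN'$ be obtained from the models by extending
coefficients from $C$ to $L'$. By faithful flatness, it is enough to show that
$\calN'$ is stable under $\mathbf{S}(\calM')$.

The ring $\Lambda_0 \otimes_{C_0} \calO_{L'}$ is profinite, so the map to it from
$A'$ extends continuously to $\wh{A}' = \prod_{\gp \nmid a} A_\gp$. Once $a$ is
inverted, the motive of $\phi$ is generated by the image of $\tau$. For $I$ prime
to $a$, its reduction modulo $I$ corresponds to the dual of the Galois module
$\phi[I]$ \cite[Proposition~1.8.3]{anderson1}. Therefore $\wh{\calM'}$ is
isoclinic of slope $0$, and
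\[
\omega(\wh{\calM'}) \cong T^\vee \otimes_{\wh{A}'} \Lambda'.
\]
In a suitable basis, the Galois image on this module contains all elementary
matrices with off-diagonal entry in $A'$. These matrices preserve
$\omega(\wh{\calN'})$.

Zariski density of a set of rational points is unaffected by field extension.
Passing from $L$ to $C$ and then to $L'$, we see that $A'$ is Zariski dense in
$\Lambda'$. So $\omega(\wh{\calN'})$ is stable under the groups
$\Res_{\Lambda'/L'} \GG_a$ of elementary matrices. These generate the smooth
group $\Res_{\Lambda'/L'} \SL_r$, since $\SL_r$ of an Artinian ring is generated
by elementary matrices. By \eqref{eq:compare}, $\calN'$ is stable under
$\mathbf{S}(\calM')$.
\end{proof}

\begin{prop} \label{prop:dense}
For every $L_0$ as above, the Zariski closure of $\Gamma$ in
$\Res_{F_v/L_0} J_v$ contains $\Res_{F_v/L_0} J_v^1$.
\end{prop}
\begin{proof}
Let $D$ be the endomorphism algebra of $M_v$ over $\Kbar$, so that
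$J_v = D^\times$. The functor $\omega$ identifies $D \otimes_{L_0} L$ with
$\prod_\lambda \End_\Lambda(W_\lambda)$. It thus identifies
$(\Res_{F_v/L_0} J_v)_L$ with
$\Res_{\Lambda/L} \prod_\lambda \GL_\Lambda(W_\lambda)$. Under this
identification $\rho_v$ is the restriction of $\rho$, because $\Gal_K^{\geo}$
acts trivially on $\omega$ of an isocrystal defined over $\overline{k}$.

By Proposition~\ref{prop:parabolic} and Lemma~\ref{lem:big}, the Zariski closure
of $\rho(\Gal_K)\,\nu(L^\times)$ contains
$Q = \Res_{\Lambda/L} \prod_\lambda \SL_\Lambda(W_\lambda)$. Now $\nu$ commutes
with $\rho$, and the commutators of $\Gal_K$ lie in $\Gal_K^{\geo}$. So the
closure of $\Gamma$ contains the commutator subgroup of $Q(\Lbar)$. This is all
of $Q(\Lbar)$, since each elementary matrix is the commutator of another one with
a diagonal matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
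The adjoint group of $J_v$ has at most two simple factors, each an inner form of
some $\PGL_n$ with $n \geq 2$. If it has none, there is nothing to prove.
Otherwise view it as a group $\calG$ over $R = F_v$ or $R = F_v \times F_v$, and
let $\Delta$ be the image of $\Gamma$. By Proposition~\ref{prop:dense} with
$L_0 = F_v$, Theorem~\ref{thm:pink} applies. Let $E$ and $\calH$ be as in that
theorem. Since $\Gamma$ is closed, it suffices to prove that $E = R$.

Fix a simple factor $\calG_i$, a form of $\PGL_n$. Let $L_0$ be the projection of
$E$ to the corresponding copy of $F_v$, and put $e = [F_v : L_0]$. The image of
$\Gamma$ in $\Res_{F_v/L_0} \calG_i$ lies in the closed subgroup $\calH_{L_0}$,
of dimension $n^2-1$. By Proposition~\ref{prop:dense}, its closure contains the
image of $\Res_{F_v/L_0} \widetilde{\calG}_i$. The latter group has dimension
$e(n^2-1)$. The kernel of its map to $\Res_{F_v/L_0} \calG_i$ lies in
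$\Res_{F_v/L_0} \GG_m$, so has dimension at most $e$. Hence
$e(n^2-2) \leq n^2-1$, which forces $e = 1$.

Thus $E$ surjects onto each factor of $R$. If $E \neq R$, then $E$ is a field
mapping isomorphically to both factors of $F_v \times F_v$. The groups
$\PGL_{r-h}$ and $\PGL_1(D_h)$ are then both obtained from $\calH$ by an
isomorphism of fields. This is impossible, as the first is split and the second
is anisotropic.
\end{proof}

\begin{remark} \label{rem:det}
The top exterior power of $M$ is the motive of a Drinfeld module of rank one,
which becomes constant over a finite extension of $K$ (see
\cite[Section~1]{dp}). So the reduced norm of $\rho_\infty$ has finite image on
$\Gal_K^{\geo}$, and $\rho_\infty(\Gal_K^{\geo})$ is commensurable with
$\SL_1(D_r)$. At $\gp_0$, the same argument controls only the product of the
determinant on $\GL_{r-h}$ and the reduced norm on $D_h^\times$. We have not
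proved that the determinant of $V_{\gp_0}(\phi)$ has open image.
\end{remark}

\section{A pure counterexample}

At a place where the isocrystals have slope $0$, the Tate conjecture holds for
all motives \cite{taguchi, tamagawa}. One might hope that at the characteristic
place it holds at least for the pure ones, which are the usual analogues of
abelian varieties. It does not.

\begin{prop} \label{prop:counter}
Let $A = k[t]$ and $K = k(y)$, and let $v$ be the place $t = 0$. There are
effective $A$-motives $M_1$ and $M$ over $K$, of characteristic $(t)$ and pure of
weight $1/2$, such that
\[
\Hom(M_1, M) \otimes_F F_v \to \Hom(M_{1,v}, M_v)
\]
is not surjective. One may take $M_1$ to be the motive of a Drinfeld module.
\end{prop}
\begin{proof}
Embed $A$ in $k[u]$ by $t = u(u+1)$, and let $\sigma$ fix $u$. Define
$M = K[u] e_0 \oplus K[u] e_1$ by
\[
\tau e_0 = u e_0, \qquad \tau e_1 = (u+1) e_1 + y e_0.
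\]
The determinant over $K[u]$ is $t$, so $M$ is an effective $A$-motive of rank $4$
and characteristic $(t)$. The submodule $M_0 = K[u] e_0$ and the quotient
$M_1 = M/M_0$ are the motives of the Drinfeld modules $t \mapsto \tau^2 + \tau$
and $t \mapsto \tau^2 - \tau$. Their isocrystals at $\infty$ have rank $2$ and
slope $-1/2$. Hence $M$ is pure of weight $1/2$, and $M_1$ is simple up to
isogeny.

The assignment $e_1 \mapsto e_1 + z e_0$ defines a $\tau$-equivariant section of
$M \to M_1$ if and only if
\begin{equation} \label{eq:split}
(1+u) z = y + u\,\sigma(z).
\end{equation}
This equation has exactly one solution in $K((u))$, namely
$z = \sum_{i \geq 0} z_i u^i$ with $z_0 = y$ and
$z_i = z_{i-1}^q - z_{i-1}$. We have
\[
K[u] \otimes_{K[t]} K((t)) = K((u)) \times K((u+1)).
\]
Using this solution on the first factor and the zero map on the second, we get a
morphism $M_{1,v} \to M_v$ whose composite with $M_v \to M_{1,v}$ is nonzero.

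It remains to check that every morphism $M_1 \to M$ over $F_K$ has zero composite
with $M \to M_1$. Otherwise, as $M_1$ is simple, the projection would have a
$\tau$-equivariant $K(t)$-linear section $s$. The extension $k(u)/k(t)$ is
separable; let $\sum_j a_j \otimes a'_j$ be its separability idempotent. Then
$\sum_j a_j s a'_j$ is a $\tau$-equivariant $K(u)$-linear section, so the
solution $z$ of \eqref{eq:split} lies in $K(u)$. Its coefficients then satisfy a
linear recurrence over $k(y)$, so their degrees in $y$ grow at most linearly. But
$z_i$ has degree $q^i$, a contradiction.
\end{proof}

The example is consistent with Theorem~\ref{thm:parabolic}, and shows what the
theorem allows when $G$ has a unipotent radical. At the place $u = 0$, the
submodule $M_0$ has larger slope than the quotient $M_1$. The slope filtration
therefore splits the extension there, and its stabilizer $H$ misses the part of
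the unipotent radical on which $\nu$ has positive weight.

\end{document}
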